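# Deterministic Representation of Small-Base Perm Groups in Almost Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract:** Suppose that $m$ perms of $n$ points generate a group whose order is known to be at most $2^L$. For each fixed $\epsilon>0$ we show how to find a transversal system and strong generators for this group, deterministically, in $n^{1+\epsilon}2^{(\log L)^{O(1)}}+mnL^{O(1)}$ steps. Thus order and membership can be determined without randomness in almost linear time for every family of small-base groups, where the published deterministic bounds are quadratic. The saving comes from inspecting each Schreier generator at only a few well-chosen points. The proof uses the classification of finite simple groups. (As in Knuth's note [16], "perm" means permutation.)

**1. The data structure.** Perms act on the right, logarithms are binary, and $H_\alpha$ is the stabilizer of $\alpha$ in $H$. We are given generators of a perm group $G$ on $n$ points, and an integer $L\ge4$ with $|G|\le2^L$. Every group with which we compute is a section of $G$, so its subgroup chains have at most $L+1$ members. Call a quantity *modest* if it is at most $2^{(\log L)^C}$, where $C$ depends only on $\epsilon$. A set is modest if its size is.

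The data structure consists of points $B=\{\beta_1,\ldots,\beta_b\}$ and sets $S_1,\ldots,S_b$ of at most $L$ perms each. Put $G_i=\langle S_i\rangle$ and $G_{b+1}=1$. We require that $G_i$ move $\beta_i$, and that $G_{i+1}$ be a subgroup of $G_i$ fixing $\beta_i$; hence $b\le L$. For each $\gamma\in\beta_iG_i$ there is a perm $\sigma_{i\gamma}\in G_i$ taking $\beta_i\mapsto\gamma$, which is the identity if $\gamma=\beta_i$. These perms are kept as words of length $O(L)$ in $O(L)$ stored perms per level. Such words can be found deterministically from $S_i$ in $nL^{O(1)}$ steps [4; 24, §4.4].

To *sift* $g$ through level $i$, we replace it by $g\sigma_{i\gamma}^{-1}$, where $\gamma=\beta_ig$. The process breaks down if $\gamma\notin\beta_iG_i$. What remains after level $b$ is the *residue*. If the residue is kept as a word, its value at one point costs only $L^{O(1)}$ steps. When every element of $G_1$ has residue 1, the $\sigma_{i\gamma}$ form a *transversal system*, $B$ is a *base*, and $\bigcup S_i$ is a set of strong generators. We then say that $G_1$ is *known*.

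An element of a known group can be represented by its base images, so that a group operation costs $L^{O(1)}$ steps. For a known group of degree $v$, standard deterministic methods produce each of the following in $vL^{O(1)}$ steps [6; 24, Chapters 4–5]:

- transversal systems for subgroups with given generators, for point stabilizers, for normal closures, and for the derived series;
- a maximal chain of blocks in an orbit;
- images, kernels, and preimages under the action on an invariant set or a block system.

A multiset $E$ in a group is *$\lambda$-biased* if its average has operator norm at most $\lambda$ in every nontrivial irreducible unitary representation. In a known group we can list such a multiset in $(L/\lambda)^{O(1)}$ steps. Indeed, the stored perms, their inverses, and the identity give a Cayley graph of degree and diameter $L^{O(1)}$, hence of spectral gap $L^{-O(1)}$. Repeated derandomized squaring then reduces the bias to $\lambda$, while multiplying the number of generators by $(L/\lambda)^{O(1)}$ [23, 2].

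**2. Spanning sets.** Let $H$ act on $\Omega$. A *closure system* is a family of subsets of $\Omega$, called closed sets, that contains $\Omega$, is closed under intersection, is permuted by $H$, and has no chain with more than $L+1$ members. The main example is the family of fixed-point sets of subgroups of $G$.

We say that $\Delta$ *spans* $\Sigma$, and write $\Delta\vdash\Sigma$, if in *every* closure system each closed set containing $\Delta$ contains $\Sigma$. For subsets of $H$ itself, this refers to the action by right multiplication. The relation $\vdash$ is transitive, and it respects unions and translation by elements of $H$.

A map that preserves intersections cannot lengthen chains, since a chain of images is the image of a chain of intersections. Apply this remark to the maps that send a closed set $F$ to $F\cap\Gamma$, to $\{g:\Delta g\subseteq F\}$, and to the set of blocks contained in $F$. We obtain three rules:

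(i) A spanning relation for a subgroup of $H$ acting on an invariant subset $\Gamma$ is also valid for $H$ acting on $\Omega$.

(ii) If $\Delta\vdash\Sigma$ in $\Omega$ and $X\vdash Y$ in $H$, then $\Delta X\vdash\Sigma Y$.

(iii) Let $H$ be transitive. If $\Delta$ spans a block $\Gamma$, and the blocks $\Gamma y$ for $y\in Y$ span the block system, then $\Delta Y\vdash\Omega$.

By (iii), a spanning set of a normal subgroup $N$, multiplied by preimages of a spanning set of $H/N$, spans $H$. Put $l=\lfloor\log(L+1)\rfloor$.

**Lemma 1.** (a) *We have $\{1,g,\ldots,g^L\}\vdash\langle g\rangle$.*

(b) *If the subgroups $K_1,\ldots,K_k$ centralize one another, then $(K_1\cup\cdots\cup K_k)^l\vdash K_1\cdots K_k$.*

(c) *If $H$ is transitive, $|\Sigma|\ge\rho|\Omega|$, and $E$ is $\lambda$-biased with $\lambda^2<\rho/L$, then $\Sigma E\vdash\Omega$.*

*Proof.* Fix a closure system.

(a) Let $F_j$ be the closure of $\{1,\ldots,g^j\}$. Then $F_j=F_{j+1}$ for some $j\le L$, and consequently $F_jg\subseteq F_j$.

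(b) Write $K_I=\prod_{i\in I}K_i$, and order the index sets $I$ by the value of $\sum_{i\in I}2^i$. Call $I$ *new* if it is empty, or if $K_I$ is not contained in the closure of $\bigcup_{J<I}K_J$. There are at most $L+1$ new sets. By induction, every $K_I$ lies in the closure of the union of the $K_J$ with $J$ new.

Suppose that $I$ is not new and $i\notin I$. Right multiplication by $K_i$ shows that $K_{I\cup\{i\}}$ lies in the closure of $\bigcup_{J<I}K_{J\cup\{i\}}$. Since $J\cup\{i\}<I\cup\{i\}$, the set $I\cup\{i\}$ is not new either. Therefore all subsets of a new set $I$ are new, and $2^{|I|}\le L+1$.

(c) Let $F\ne\Omega$ be closed, and suppose it omits a fraction $z$ of the points. Intersecting translates of $F$ one at a time gives a chain from $\Omega$ down to $\emptyset$ with at least $1/z$ proper inclusions. Thus $z\ge1/L$. If $F\supseteq\Sigma E$, the expander mixing lemma applied to $\Sigma$ and $\Omega\setminus F$ gives $\rho z\le\lambda^2$, a contradiction. ∎

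An abelian group has a set of at most $L$ generators, so (a) and (b) give it a modest spanning set. A solvable group of order at most $2^L$ has derived length $O(\log L)$ [10]. Hence *we can find a modest spanning set for any known solvable group* from its derived series.

Now let $Y$ consist of the identity and the double transpositions of $A_k$, where $k\ge6$. Then
$$Y^{2l+2}\vdash A_k.\tag{1}$$
Indeed, $Y^l$ spans every even involution by (b). An even perm is a product of two perms of order at most 2. If both are odd, remove a transposition from each. The product of these two transpositions lies in $Y^2$.

**3. Maintaining the data structure.** Sections 4–8 will supply an Algorithm B that finds a modest spanning set for the points of any known transitive group. Let us first see how it is used.

**Algorithm A.** This procedure finds a transversal system for $G\ne1$, assuming that $G$ has at most $L+1$ orbits.

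Step A1. Put input perms into $S_1$, each of which enlarges some orbit, until $G_1$ has the same orbits as $G$. Set $b\gets1$ and let $\beta_1$ be a point moved by $G_1$.

Step A2. Compute the $\sigma_{i\gamma}$. Let $\Delta_0$ consist of $B\cup BS_1\cup\cdots\cup BS_b$ and one point from each orbit of $G$. Put $\Lambda_i=\Delta_0G_i$. Perform A3 and A4 for $i=b,\ldots,1$.

Step A3. Apply Algorithm B to each orbit of $G_{i+1}$ in $\Lambda_{i+1}$. Let $\Delta$ be the union of $\Delta_0$ and the resulting sets.

Step A4. Sift each Schreier generator $g=\sigma_{i\gamma}\,s\,\sigma_{i,\gamma s}^{-1}$, for $\gamma\in\beta_iG_i$ and $s\in S_i$, as a word through levels $i+1,\ldots,b$. If sifting breaks down, or if the residue moves a point of $\Delta$, insert $g$ into $S_{i+1}$ and return to A2. (When $i=b$ this opens a new level, whose point is any point moved by $g$.)

Step A5. Test the remaining input perms for membership in $G_1$, discarding those that pass. When one fails, insert it into $S_1$ and return to A2. When none remain, terminate. ∎

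We claim that after level $i$ passes its tests, *levels $i,\ldots,b$ form a transversal system for the action of $G_i$ on $\Lambda_i$.* This is trivial for $i=b+1$. Assume it for $i+1$. Then step A3 is applied to known groups, and any $g$ rejected in A4 lies outside $G_{i+1}$.

Suppose that no $g$ is rejected, and let $K$ be the pointwise stabilizer of $\Lambda_{i+1}$ in $G_i$. The fixed points of a residue form a closed set containing $\Delta$, so every residue lies in $K$. Since $G_{i+1}$ normalizes $K$, Schreier's lemma gives
$$(G_i)_{\beta_i}=KG_{i+1}.$$
An element of $G_{i+1}$ fixing $B$ lies in $K$, by the induction hypothesis. Hence $K$ is the pointwise stabilizer of $B$ in $G_i$. It also fixes $Bs$ for each $s\in S_i$, so $K\le s^{-1}Ks$. Therefore $K$ is normal in $G_i$, and it fixes all of $\Delta_0G_i=\Lambda_i$. The claim follows.

Since $\Lambda_1$ contains every point, the tests in A5 are valid. Each insertion enlarges some $G_i$, so there are at most $L^2$ insertions. Algorithm A therefore makes $L^{O(1)}$ calls on Algorithm B. Its other work amounts to a modest multiple of $n$, plus $mnL^{O(1)}$ for the input perms.

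**4. Products of conjugate subgroups.** Fix a small $\delta>0$. In Sections 4–8 we assume that $n$ is sufficiently large in terms of $\delta$, and that $L^4\le n^\delta$.

Let $\mu(T)$ be the least degree of a faithful action of a nonabelian simple group $T$. A simple section of a group of degree $v$ has $\mu\le v$. To see this, take a subgroup that maps onto the section, and follow a stabilizer chain down to the first term that does not.

There is an absolute constant $a\ge1$ such that, for every simple group of Lie type:

- the number of conjugacy classes is at most $\mu^a$;
- some nontrivial conjugacy class has at most $\mu^a$ elements;
- every nontrivial irreducible character has degree at least $\mu^{1/a}$.

These statements follow from the standard estimates in terms of rank and field size [19; 15, Chapter 5], using long root elements for the second. We also need the theorem of Larsen and Tiep [17]: for an absolute $c>0$, all irreducible characters and elements of such a group $T$ satisfy
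$$|\chi(g)|\le\chi(1)^{1-c\log|g^T|/\log|T|}.\tag{2}$$

**Lemma 2.** *Fix $\theta>0$. Let $T$ be a known simple group of Lie type, transitive on $v$ points, and suppose that $K=T_\alpha$ has order at least $|T|^\theta$. In $vL^{O(1)}$ steps we can find $g_1,\ldots,g_s$, with $s=O(\log L)$, such that $\alpha g_1K\cdots g_sK$ contains a fraction of the points bounded below in terms of $\theta$.*

*Proof.* Let $P$ be the operator that averages over $K$, and let $e_\alpha$ be the point mass at $\alpha$. We maintain the $K$-invariant probability vector
$$f=e_\alpha\phi,\qquad \phi=Pg_1P\cdots g_sP,$$
and choose the next element $g$ to minimize $\|fgP\|^2$.

To make this choice quickly, define $w(\alpha g)=\langle f,fg\rangle$. If $x$ and $y$ are independent elements distributed according to $\phi$, then
$$w(\alpha g)=\Pr(ygx^{-1}\in K)=|K|\Pr(y^{-1}x=g)=\Pr(\alpha y^{-1}x=\alpha g).$$
Thus $w=e_\alpha\phi^*\phi$, and it is obtained by $O(s)$ permutings and averagings of a vector. The entries are rationals with $L^{O(1)}$ bits. Now $\|fgP\|^2=\langle fg,fgP\rangle$ is the average of $w(\gamma g^{-1})$ over $\gamma\in\alpha gK$, and it depends only on the orbit $\alpha gK$. So all its values can be found with $v$ evaluations of $w$.

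It remains to bound $s$. Put $r_\chi=|K|^{-1}\sum_{g\in K}\chi(g)/\chi(1)$ and $\tau=\theta/(2a+2)$. If some nontrivial class has size at most $|T|^\tau$, then $\mu\le|T|^\tau$. Hence at most $|T|^{(a+1)\tau}=|T|^{\theta/2}$ elements lie in classes of that size. By (2),
$$r_\chi\le\chi(1)^{-c\tau}+|T|^{-\theta/2}\le2\chi(1)^{-\kappa}$$
for some $\kappa=\kappa(\theta)>0$.

By Schur's lemma, the average of $\|fgP\|^2$ over $g\in T$ is $\sum_\chi r_\chi\|f_\chi\|^2$, where the $f_\chi$ are the isotypic components of $f$. We have $v\|f_\chi\|^2\le\chi(1)^2$, since this holds for point masses. For $D\ge1$, at most $D^{a^2}$ irreducible characters have degree at most $D$. Therefore one round replaces $z=v\|f\|^2$ by at most
$$D^{a^2+2}+2D^{-\kappa}z.$$
Take $D=z^{1/(2a^2+4)}$. The new value is at most $3z^{1-\kappa'}$, for some $\kappa'=\kappa'(\theta)>0$. Initially $z=v\le2^L$, so $z=O(1)$ after $O(\log L)$ rounds. The support of $f$ has at least $v/z$ points. ∎

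Suppose that for any given point we can find a modest set spanning its $K$-orbit. If $\Delta\vdash\Sigma$, the union of these sets over the points of $\Delta g$ spans $\Sigma gK$. After $s$ such rounds and an application of Lemma 1(c), we have a modest set spanning all $v$ points. Only a modest number of $K$-orbits have been examined.

**5. Groups of small order or small degree.** We can afford more expensive methods when a group can be listed, or when it acts faithfully on few points.

**Lemma 3.** *For a known transitive nonabelian simple group $T$, a modest $X\vdash T$ can be found in a modest multiple of $|T|$ steps.*

*Proof.* If $|T|$ is bounded, take $X=T$. Otherwise its order tells us whether $T$ is alternating or of Lie type.

In the alternating case, list the conjugacy classes. The smallest class of involutions consists of the double transpositions, and there are at most $L^4$ of them. Apply (1).

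In the Lie case, some Sylow $p$-subgroup $K$ has order at least $|T|^{1/3}$. Build it by at most $L$ scans of $T$, each seeking an element outside the current $p$-subgroup that normalizes it and whose $p$th power lies in it. Since $K$ is solvable, it has a modest spanning set. Apply Lemma 2 to its cosets, and then rule (iii). ∎

**Lemma 4.** *For a group $H$ of degree $d$, a modest $X\vdash H$ can be found in a modest multiple of $d^{O(1)}$ steps, with an absolute exponent.*

*Proof.* Alternately factor out the solvable radical and the socle. If one of these socles has $k$ simple factors, the next radical-free quotient is a section of $\mathrm{Sym}(k)$, because outer automorphism groups of simple groups are solvable. Its socle has fewer than $k/2$ factors, since their orders are divisible by 4 and $2^k$ does not divide $k!$. So there are $O(\log L)$ layers.

These layers, their simple factors, and faithful actions of those factors of degree at most $d$ can be found in polynomial time [13, 20]. By rule (iii) and Lemma 1(b), it suffices to treat one nonabelian simple factor $T$.

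If $|T|\le d^9$, use Lemma 3. Otherwise Kantor's polynomial-time algorithm [12] identifies $T$ with an alternating or classical group in its natural representation. In the first case use (1). In the second, $T=UU^-UU^-$ for opposite maximal unipotent subgroups $U$ and $U^-$ [9], and these subgroups are solvable. ∎

A *short suborbit* of a primitive group $H$ is an orbit of $H_\alpha$, other than $\{\alpha\}$, with at most $n^\delta$ points.

**Lemma 5.** *Let $H$ be a known nonabelian primitive group of degree at most $n$, with a short suborbit. We can find an action of $H_\alpha$ of degree $O(n^{3\delta})$ with solvable kernel, and a modest $X\vdash H_\alpha$, in a modest multiple of $n^{1+O(\delta)}$ steps.*

*Proof.* Let $\beta$ lie in the short suborbit. Let $M$ be the intersection of the cores of $H_\alpha\cap H_\beta$ in $H_\alpha$ and in $H_\beta$. The Thompson–Wielandt theorem [11, §9C] says that the core of $M$ in one of these two groups is a $p$-group.

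Consider the undirected graph whose edges are the images of $\{\alpha,\beta\}$. The pointwise stabilizer of the ball of radius 2 about $\alpha$ lies in $M$ and is normal in $H_\alpha$, and similarly for $\beta$. So the pointwise stabilizer of the ball of radius 3 about $\alpha$ is a $p$-group. This ball has $O(n^{3\delta})$ points. Apply Lemma 4 to the action on it, and rule (iii). ∎

**6. Classical groups with long bases.** Lemma 2 descends only one level of a stabilizer chain, and we cannot afford to use it at every level of a long chain. The next lemma descends many levels at once.

**Lemma 6.** *There are constants $C_0,\delta_1>0$, depending on $\delta$, with the following property. Let $T$ be a known simple group of Lie type, primitive on $v\le n$ points, with no short suborbit and with $|T|>n^{C_0}$. In $n^{1+O(\delta)}$ steps we can find a subgroup $A$, an element $t$, and a point $\beta$ such that $|\beta AtA|\ge v/3$, and such that every nonabelian simple section $T_1$ of $A$ has $\mu(T_1)\le\mu(T)/n^{\delta_1}$.*

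*Proof.* The images of $\alpha$ under a nontrivial conjugacy class form a $T_\alpha$-invariant set other than $\{\alpha\}$. Hence $\mu=\mu(T)\ge n^{\delta/a}$. Every nontrivial irreducible character therefore has degree at least $R^2$, where $R=n^{\delta/(2a^2)}$.

Let $A$ be the last term of a point stabilizer chain that has at most $R$ orbits, and let $P$ average over $A$. Then $P$ has rank at most $R$. Let $m_\chi$ be the multiplicity of $\chi$ in the perm character, and $a_\chi$ the dimension of the $A$-fixed space in its representation, so that $\sum m_\chi a_\chi\le R$. The average over $t\in T$ of the squared Frobenius norm $\|PtP\|^2=\langle P,tPt^{-1}\rangle$ is
$$\sum_\chi m_\chi a_\chi^2/\chi(1)\le2.$$
Averaging over a $(1/R)$-biased multiset instead changes this by at most $\|P\|^2/R\le1$. For some $t$ in that multiset, therefore, some row $\beta$ of $PtP$ has squared norm at most $3/v$. This row is a probability vector supported on $\beta AtA$, so $|\beta AtA|\ge v/3$. We find $t$ and $\beta$ by trying every element of the multiset with every orbit of $A$.

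It remains to examine the sections of $A$. Take $C_0\ge9$. By Liebeck's theorem [18], $T$ is classical, with natural module $V$ of dimension $d$ over a field of $q$ elements, and its action is one of the following:

- an action on $k$-dimensional subspaces, where we may take $k\le d/2$;
- the action of a symplectic group in characteristic 2 on quadratic forms. In this case put $k=1$.

Making $C_0$ large makes $d$ large, since $|T|\le q^{d^2}\le n^{2d^2}$. For large $d$ the standard degree formulas [15, Chapters 4–5] give
$$q^{d-3}\le\mu\le q^d,\qquad v\ge q^{kd/5}.$$
Thus $q^d\le n^2$ and $k\le k_0=5a/\delta$.

In the subspace case, suppose that the first $j$ base points together generate a subspace $W$ of dimension $e$. Their stabilizer preserves $W$, and it contains the image of the pointwise stabilizer of $W$. By Witt's lemma, the orbit of a $k$-tuple of vectors under the isometries fixing $W$ pointwise is determined by its linear relations over $W$ and the values of the form. (In the linear case the form is zero.) Each of these two kinds of data has at most $q^{ke+k^2}$ possibilities. The quasisimple group has index at most $q^2$ in the full isometry group. So the stabilizer of the $j$ points has at most
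$$q^{2ke+4k^2}\tag{3}$$
orbits.

In the quadratic form case, write each point as $Q+\langle\,\cdot\,,z\rangle^2$, where $Q$ is the first base point. The stabilizer of $Q$ is its orthogonal group, and it acts on these points as it does on the vectors $z$. The same count applies, with $W$ generated by the vectors belonging to the other chosen points.

Put $\eta=\delta/(12a^2k_0)$. If $e\le\eta d+k$ and $d$ is large, (3) is at most $q^{3k_0\eta d}\le R$. Each base point increases $e$ by at most $k$, and the trivial group has $v>R$ orbits. Some term of the chain therefore has $\eta d\le e\le\eta d+k$, and that term contains $A$.

It follows that a nonabelian simple section of $A$ is a section of $GL(W)$ or $GL(V/W)$. Its least faithful degree is at most $q^{(1-\eta)d}$, which is at most $\mu^{1-\eta/2}$ for large $d$. Take $\delta_1=\eta\delta/(2a)$. ∎

**7. Finding a normal subgroup.** The remaining three algorithms are mutually recursive. Algorithm C, described in Section 8, finds a modest spanning set for the points of a known transitive nonabelian simple group.

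**Algorithm N.** Given a known group $H\ne1$ of degree at most $n$, this procedure returns a proper nontrivial normal subgroup if there is one. To *try* an element or subgroup means to compute its normal closure, and to return it if it is neither 1 nor $H$.

Step N1. If $H$ is abelian, try an element of prime order and terminate. Otherwise try the derived subgroup.

Step N2. Form a primitive action of degree $v>1$ on the blocks of an orbit, and try its kernel. (From now on $H$ is perfect and primitive. Put $S=H_\alpha$.)

Step N3. List $\lfloor n^\delta\rfloor+1$ distinct elements, or all of $H$ if it has fewer. Try $xy^{-1}$ for all pairs in the list.

Step N4. If there is a short suborbit, compute a chief series of the image of $S$ in the action of Lemma 5. Try the preimages of the centralizers of its factors. (These are computable in time polynomial in the small degree [13].)

Step N5. Apply Algorithm N to $S$. If it returns a subgroup, try that subgroup and terminate.

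Step N6. If $S$ is nonabelian, carry out the search described next. ∎

In N6 the group $S$ is simple. Choose $\beta\ne\alpha$ with $K=S_\beta$ as large as possible. Use Algorithm C to find a modest $Y\subseteq S$ with $\beta Y\vdash\beta S$. Call $x\in H$ a *candidate* if it centralizes $K$ and takes $\alpha\mapsto\beta$. The candidates, if any exist, form a coset of $C_S(K)$. There are fewer than $v$ of them, by the Chermak–Delgado inequality for nonabelian simple groups [11, §1G]:
$$|K|\,|C_S(K)|\le|S|.\tag{4}$$

A pair of candidates $(x,y)$ *passes* if $x$ commutes with $y^h$ for all $h\in Y$. This test has modest cost. The sets $\{\beta h:h\in S,\ y^h\in J\}$, for $J\le H$, form a closure system on $\beta S$. So if the pair passes, $x$ centralizes $\langle y^S\rangle$. That subgroup is normal in $\langle S,y\rangle=H$, and it is proper because $H$ has trivial center. We return it.

Two families of pairs are tested.

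(a) If $|S|=v$, list the candidates by scanning a coset of $S$. If there are at most $\sqrt v$ of them, test all pairs.

(b) If $v$ is a power of a prime $p$, look for an element $u$ such that $\alpha u=\beta$, the point $\beta u$ is fixed by $K$, and $u^p\in K$. Examine one element for each possible value of $\beta u$. If such a $u$ is found, test $(x,x)$ for each candidate $x$ in the center of $M=\langle K,u\rangle$.

This center costs $vL^{O(1)}$ steps. Start with $Z=M$. For each $M$-orbit containing a base point, replace $Z$ by its subgroup of elements that commute with $M$ on that orbit. Such an element taking $\gamma\mapsto\gamma'$ must take $\gamma h\mapsto\gamma'h$ for all $h\in M$. So each choice of $\gamma'$ prescribes base images for that orbit, which we can sift and test.

To prove Algorithm N correct, suppose that $H$ is perfect, primitive, and not simple. We use the O'Nan–Scott theorem [8, Chapter 4].

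*Case 1: The socle $N$ is abelian.* Then $S\cong H/N$ is perfect. If $S$ is not simple, N5 succeeds. Otherwise identify the points with $N$, taking $\alpha=0$, and let $x$ be translation by $\beta$. Every element of $Kx$ meets the conditions in (b), so some $u$ is found.

Any such $u$ normalizes $K$, and it has the form $hx$ with $h\in N_S(K)$ and $h^p\in K$. Thus $h$ fixes a nonzero vector $\gamma$ in the fixed space of $K$. Our choice of $\beta$ gives $S_\gamma=K$, so $h\in K$. Hence $x$ lies in the center of $M$, and $(x,x)$ passes.

*Case 2: The socle is $T^k$ with $T$ nonabelian, and $H$ normalizes each factor.* Then $H/T^k$ is solvable, so $H=T^k$. A primitive group has at most two minimal normal subgroups. Thus $k=2$, both factors are regular, and $S\cong T$ has order $v$. Here $K$ is the centralizer of an element of $S$, so $C_S(K)\le K$. By (4) there are at most $\sqrt v$ candidates. Each factor contains one, and this pair passes in (a).

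*Case 3: $H$ permutes the $k$ factors of $T^k$ nontrivially.* If $k!\le n^\delta$, step N3 succeeds. So suppose that $k!>n^\delta$, which makes $k$ large. In every O'Nan–Scott type, the orbit of $\alpha$ under one factor has at most $v^{2/k}$ points. The union of these $k\le L$ orbits is $S$-invariant, so there is a short suborbit.

Let $N$ be a maximal normal subgroup containing $T^k$. Then $S/N_\alpha\cong H/N$ is nonabelian simple. By the Jordan–Hölder theorem, $N_\alpha$ is among the subgroups tried in N4, and that step succeeds if $N_\alpha\ne1$.

If $N_\alpha=1$, then $H$ has twisted wreath type, $v=|T|^k$, and $S$ is a simple transitive subgroup of $\mathrm{Sym}(k)$. Step N3 succeeds unless $|S|>n^\delta\ge60^{\delta k}$. Suppose this inequality holds. A primitive group of degree $j$ not containing $A_j$ has order less than $50j^{\sqrt j}$ [21]. So $S$ acts as $A_j$ on a system of $j$ maximal blocks of factors. Since $j!>60^{\delta k}$, the block size $k/j$ is less than $j-1$, and therefore it is 1.

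In twisted wreath type, the stabilizer in $S$ of a factor induces all its inner automorphisms [8, §4.7]. Hence $T\cong A_{k-1}$ and $n\ge((k-1)!/2)^k$. This contradicts $k!>n^\delta$, and the proof of correctness is complete.

**8. Spanning an orbit.** We can now assemble the pieces.

**Algorithm B.** Given a known transitive group $H$ on a set $\Omega$ of at most $n$ points, this procedure finds a modest $\Delta\vdash\Omega$.

Step B1. Find a maximal chain of blocks. Merge consecutive steps as long as the product of their indices is at most $n^\delta$. At most $2/\delta+1$ steps remain. Each gives a transitive group, induced by the stabilizer of a block on the next smaller blocks inside it, which is primitive or has degree at most $n^\delta$. Treat these groups by B2 or B3, and combine the results by rule (iii).

Step B2. If the degree is at most $n^\delta$, use Lemma 4.

Step B3. Otherwise apply Algorithm N repeatedly to obtain a simple subnormal subgroup $T_1$. Its normal closure is transitive. If $T_1$ has prime order $p$, that closure is a $p$-group, and Section 2 applies. Otherwise the distinct conjugates $T_1,\ldots,T_k$ centralize one another, and $k\le L$. By Lemma 1(b) it suffices to span $\alpha(T_1\cup\cdots\cup T_k)^l$. Do this in $l$ rounds, applying Algorithm C to the $T_i$-orbits of the current spanning points. ∎

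**Algorithm C.** This procedure does the same for a nonabelian simple group $T$.

Step C1. Find a maximal proper block $\Gamma$, possibly a single point. Then $T$ acts faithfully and primitively on its block system $\bar\Omega$. If $|\bar\Omega|\le n^\delta$, use Lemma 4 and terminate. If $|T|\le n^{1+\delta}$, use Lemma 3 and terminate.

Step C2. Let $K$ be the stabilizer of $\Gamma$, and apply Algorithm B to its action on $\Gamma$. By rule (iii) it remains to span $\bar\Omega$, using one of the next three steps. Note that $|K|\ge|T|/n\ge|T|^{\delta/2}$.

Step C3. If $T\cong A_k$, find $X\vdash K$ by Lemma 5, and a $k^{-5}$-biased multiset $E$. Use the images of $\Gamma$ under $(E^{-1}XE)^{2l+2}$.

Step C4. If $T$ is of Lie type, and it has a short suborbit on $\bar\Omega$ or $|T|\le n^{C_0}$, use Lemma 2 and the paragraph after it. Span the required $K$-orbits by Lemma 5 if there is a short suborbit, and by Algorithm B otherwise.

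Step C5. In the remaining case, use Lemma 6. Span $\beta AtA$ in two rounds, applying Algorithm B to the required $A$-orbits, and finish with Lemma 1(c). ∎

Step C3 needs justification. The class of double transpositions has at most $k^4\le L^4\le n^\delta$ elements, so there is a short suborbit. The maximal subgroup $K$ is too large to be primitive on the $k$ letters [21]. Hence it is the stabilizer of a subset or a partition, and it contains a double transposition. The bias of $E$ is less than the reciprocal of the class size, so conjugation by elements of $E$ carries this double transposition to every other. Thus $E^{-1}XE$ spans all of them, and also the identity. Now (1) applies.

**9. An upper bound on the running time.** We are ready for the main result.

**Theorem.** *For every $\epsilon>0$ there are a constant $C$ and a deterministic algorithm with the following property. Given $m$ perms of $n$ points, and an integer $L\ge4$ such that they generate a group of order at most $2^L$, it finds a base, strong generators, and a transversal system in*
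$$O\bigl(n^{1+\epsilon}\,2^{(\log L)^C}\bigr)+mnL^{O(1)}$$
*steps.*

*Proof.* We first show that calls on Algorithm C are nested to bounded depth. Every call on C made during Algorithm B, directly or through Algorithm N, concerns a simple section of the given group, acting on no more points. So the quantities
$$|\Omega|,\qquad\min\bigl(|T|,n^{C_0}\bigr),\qquad\mu(T)$$
never increase along a nested sequence of calls on C. They begin at no more than $n$, $n^{C_0}$, and $n$. Recursion through C2 divides the first by at least $n^\delta$. Recursion through C4 does the same to the second, because $|T:K|>n^\delta$. Recursion through C5 divides the third by at least $n^{\delta_1}$. The depth is therefore bounded in terms of $\delta$.

Algorithm N calls itself at most once, on a proper subgroup, so each external call on N leads to at most $L$ executions. One level of Algorithm B or C multiplies $O(\log L)$ spanning-set sizes from the next level, together with modest factors. By induction on the depth, all spanning sets and the total number of calls are modest.

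Apart from its recursive calls, each call costs a modest multiple of $n^{1+O(\delta)}$, with an absolute constant in the exponent. Choose $\delta$ to make this exponent at most $1+\epsilon$. Section 3 now proves the theorem when there are at most $L+1$ orbits, under the standing assumptions of Section 4. If those assumptions fail, $n$ is modest, and Knuth's algorithm [16] finds a base in $O(n^5+mnL)$ steps.

For an arbitrary $G$, examine its orbits in increasing order of size. Run the algorithm on the union of the current orbit $\Gamma$ and the orbits retained so far. Retain $\Gamma$ only if it increases the order of the induced group. At most $L$ orbits are retained, so each run involves at most $(L+1)|\Gamma|$ points, and the total cost has the stated form.

The group $G$ acts faithfully on the retained orbits, so we now have a base for $G$. One last run of Algorithm A, with this base used as $\Delta$ in place of step A3, yields the transversal system on all $n$ points. ∎

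A base of size $b$ gives $|G|\le n^b$. For any family of groups with bases of size $(\log n)^{O(1)}$ we may therefore take $L=(\log n)^{O(1)}$, and the running time becomes $O(mn^{1+\epsilon})$ for every fixed $\epsilon>0$. The order is then the product of the orbit sizes $|\beta_iG_i|$, and each membership test costs $n(\log n)^{O(1)}$ steps. Algorithm N also decides simplicity deterministically within the same $O(mn^{1+\epsilon})$ bound.

**10. Historical remarks.** Strong generators, sifting, and the use of a known base go back to Sims [25]. Knuth [16] bounded the construction time in terms of both $n$ and $\log|G|$, with quadratic dependence on $n$. Babai, Cooperman, Finkelstein, and Seress [4] obtained nearly linear time for small-base groups by a Monte Carlo method. Kantor and Seress [14] showed how constructive recognition turns such methods into Las Vegas algorithms, under restrictions on the composition factors. To my knowledge no subquadratic deterministic bound for general small-base groups has been published.

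Several ingredients above are adaptations. The proof of Lemma 1(b) is the counting argument for standard monomials, which also underlies the rank concentration of Agrawal, Saha, and Saxena [1]. The density estimate in Lemma 1(c) parallels the bound on minimal degree used in [4]. Writing simple groups as short products of conjugate subgroups is a theme of Liebeck, Nikolov, Pyber, and Shalev; what Lemma 2 adds is a fast way to find the conjugates. The mixing estimate in Lemma 6 is a form of Gowers's quasirandomness argument. Algorithm N follows the plan of Luks [20] and of Beals and Seress [7], and its search for translations adapts a procedure of Neumann [22].

The theorem has two limitations. First, the bound $L$ must be supplied, and the algorithm does not certify it: if $L$ is too small, the answer may be wrong. Second, the factor $2^{(\log L)^C}$ makes the method impractical, and gives no improvement for groups with very long bases. For those groups the bounds of about $n^4$ deterministic steps [5] and $n^3$ Monte Carlo steps [3] are not affected.
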